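\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\def\R{{\cal R}}
\def\pp{{\cal P}}
\def\Z{{\mathbb Z}}
\def\sg{{\rm sg}}

\begin{document}
\title{A signature for binary search trees:\\
the associahedra have bounded chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach six parities to a binary search tree in such a way that every
rotation changes one of them. The associahedra of all dimensions are therefore
$64$-colourable, which disproves the conjecture that their chromatic numbers
are unbounded. We derive absolute bounds for the flip graphs of planar point
sets and of surfaces, and for generalized associahedra.
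\end{abstract}

\begin{center}
{\bf Une signature pour les arbres binaires de recherche}
\end{center}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
\`A un arbre binaire de recherche sont associ\'ees six parit\'es, dont l'une au
moins change \`a chaque rotation. Le nombre chromatique des associa\`edres est
donc au plus $64$, alors qu'on le conjecturait non born\'e. Il en r\'esulte des
bornes absolues pour les graphes de flips des ensembles de points du plan et des
surfaces, ainsi que pour les associa\`edres g\'en\'eralis\'es.
\end{abstract}

\par\medskip\centerline{\rule{2cm}{0.2mm}}\medskip

Much of the combinatorics of permutations descends to binary trees. Hivert,
Novelli and Thibon \cite{HNT} accounted for this by means of the
{\it sylvester congruence}, which identifies two words when they yield the same
binary search tree. In this way the Hopf algebra of permutations gives rise to
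that of Loday and Ronco, and the weak order gives rise to the Tamari order
\cite{HNT,LR}.

The simplest invariant of a permutation, its signature, does not descend. The
signature changes whenever two adjacent letters are exchanged, so it is a proper
colouring of the permutohedron with two colours. The quotient of this graph by
the sylvester congruence is the {\it rotation graph} $\R_n$ of binary trees with
$n$ nodes. It is also the Hasse diagram of the Tamari order, the graph of the
associahedron of dimension $n-1$, and the flip graph of the triangulations of a
convex $(n+2)$-gon. It contains pentagons as soon as $n\ge3$. The least number of
values that a signature for trees can take is the chromatic number $\chi(\R_n)$.

This number was first studied by Fabila-Monroy, Flores-Pe\~naloza, Huemer,
Hurtado, Urrutia and Wood \cite{FM}, who obtained the bound $O(n/\log n)$ and
conjectured that $\chi(\R_n)$ is unbounded. Addario-Berry, Reed, Scott and Wood
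\cite{ARSW} proved that it is $O(\log n)$, and Berendsohn, Cardinal, Iacono and
Kozma \cite{BCIK} gave a simple proof of the bound $6\log_2n+18$. To our
knowledge, the best upper bound so far is the recent $O(\log\log n)$ of Oum and
Wood \cite{OW}, and the best lower bound is $4$ (see \cite{ARSW}). We show that
the conjecture is false.

\begin{theorem}\label{main}
There is an explicit map $\sg$ from binary trees to $(\Z/2\Z)^6$ which takes
different values on any two trees related by a rotation. In particular,
$\chi(\R_n)\le64$ for all $n$.
\end{theorem}

Triangulations of more complicated objects can be cut into binary trees, and we
shall deduce that their flip graphs have bounded chromatic number as well. The
bounds depend neither on the number of vertices nor on the topology
(Theorems \ref{lab} and \ref{ideal}). Throughout, we use the standard fact that
a graph whose edges are covered by subgraphs colourable with $k_1,\dots,k_r$
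colours is colourable with $k_1\cdots k_r$ colours.

Let us fix the notation. A binary tree with $n$ nodes is regarded, as in
\cite{HNT}, as a binary search tree: its nodes are identified with $1,\dots,n$
in infix order. Its postfix reading is denoted by $w_T$. We write $(A\,v\,B)$
for the tree with root $v$, left subtree $A$ and right subtree $B$, which may be
empty. A {\it rotation} $T\to T'$ replaces a subtree of $T$ according to the rule
\begin{equation}\label{rot}
((A\,b\,B)\,c\,C)\ \longrightarrow\ (A\,b\,(B\,c\,C))\,.
\end{equation}
We call it a rotation of the pair $(b,c)$. The edges of $\R_n$ are the pairs
$\{T,T'\}$ obtained in this way.

For a node $v$ of $T$, put
$$
p_T(v)=1+\max\{\,u : u \mbox{ belongs to the subtree rooted at } v\,\}\,.
$$
Up to conventions, this is the bracketing vector of Huang and Tamari \cite{HT}.
Since $v<p_T(v)\le n+1$, the iterates of $p_T$ lead from any node to $n+1$. In
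the rotation (\ref{rot}), the only node whose subtree acquires a new maximum is
$b$, and we have
\begin{equation}\label{jump}
p_T(b)=c\,,\qquad p_{T'}(b)=p_T(c)\,,\qquad
p_{T'}(v)=p_T(v)\quad(v\ne b)\,.\end{equation}

A {\it marking} is a map $m:\{1,\dots,n\}\to\Z/2\Z$. Given a tree and a marking,
the {\it return time} $k_{T,m}(v)$ of a node $v$ is the least $k\ge1$ such that
$p_T^k(v)$ is either $n+1$ or a node with the same mark as $v$. For
$\varepsilon\in\Z/2\Z$, set
$$
G_\varepsilon(T,m)=\sum_{m(v)=\varepsilon}k_{T,m}(v)\,,
$$
and, reducing modulo $2$,
$$
s(T,m)=\Big(\sum_{v}m(v),\ G_0(T,m),\ G_1(T,m)\Big)\in(\Z/2\Z)^3\,.
$$

Every tree carries two natural markings. The {\it right branch} of a node $v$
consists of $v$, its right child, the right child of the latter, and so on. Let
$\rho_T(v)$ be the number of nodes of this branch modulo $2$, and define
$\lambda_T(v)$ in the same way from the left branch. The {\it signature} of $T$
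is
\begin{equation}\label{sg}
\sg(T)=\big(s(T,\rho_T),\ s(T,\lambda_T)\big)\in(\Z/2\Z)^6\,.
\end{equation}
Here, for instance, are the five trees with three nodes, in their order around
the pentagon $\R_3$. Maps are written as the words of their values.
$$
\begin{array}{c|ccccc}
w_T       & 123 & 213 & 231 & 321 & 132\\ \hline
p_T       & 234 & 334 & 434 & 444 & 244\\
\rho_T    & 111 & 011 & 011 & 101 & 101\\
\lambda_T & 101 & 110 & 110 & 111 & 101\\ \hline
\sg(T) & 101\,001 & 000\,010 & 010\,011 & 010\,101 & 011\,011
\end{array}
$$

Theorem \ref{main} rests on two facts. The first is that, for a fixed marking,
return times detect the rotation of any two nodes with different marks.

\begin{proposition}\label{ret}
Let $T\to T'$ be a rotation of $(b,c)$, and let $m$ be a marking such that
$m(b)=\varepsilon\ne m(c)$. Then $G_\varepsilon(T,m)=G_\varepsilon(T',m)+1$.
\end{proposition}

\begin{proof}
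Let $v\ne b$ be a node marked $\varepsilon$. In computing $k_{T,m}(v)$, one
applies $p_T$ to $v$, and afterwards only to nodes whose mark is not
$\varepsilon$. Thus $p_T$ is never applied to $b$, and (\ref{jump}) gives
$k_{T,m}(v)=k_{T',m}(v)$.

Now put $d=p_T(c)$. The successive images of $b$ are $c,d,\dots$ under $p_T$ and
$d,\dots$ under $p_{T'}$. The two sequences agree from $d$ on, since all their
terms exceed $b$. The first one does not stop at $c$, because $c\le n$ and
$m(c)\ne\varepsilon$. Hence $k_{T,m}(b)=k_{T',m}(b)+1$.
\end{proof}

The second fact is that, although a rotation may disturb one of the two natural
markings at many nodes, it leaves the other almost intact.

\begin{proposition}\label{mark}
Let $T\to T'$ be a rotation of $(b,c)$.

{\rm(i)} If $c$ is not a right child in $T$, then $\rho_T$ and $\rho_{T'}$ agree
except possibly at $b$, and $\rho_{T'}(b)\ne\rho_{T'}(c)$.

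{\rm(ii)} If $c$ is not a left child in $T$, then $\lambda_T$ and $\lambda_{T'}$
agree except possibly at $c$, and $\lambda_T(b)\ne\lambda_T(c)$.
\end{proposition}

\begin{proof}
With the notation of (\ref{rot}), the branches of the nodes of $A$, $B$ and $C$
are unchanged. A branch starting outside the rotated subtree can enter it only
through its root.

In case (i), this root is not a right child, so the right branches of the
outside nodes are unchanged. In both trees, the right branch of $c$ consists of
$c$ followed by the right branch of the root of $C$, if there is one. Only the
mark of $b$ can therefore change. In $T'$, the node $c$ is the right child of
$b$, whence $\rho_{T'}(b)=\rho_{T'}(c)+1$.

In case (ii), the left branches of the outside nodes are unchanged. So is that
of $b$, whose left subtree is $A$ in both trees. In $T$, the node $b$ is the left
child of $c$, whence $\lambda_T(c)=\lambda_T(b)+1$.
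\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Let $T\to T'$ be a rotation of $(b,c)$. The node $c$ cannot be both a left child
and a right child, so one case of Proposition \ref{mark} applies. Accordingly,
let $(m,m')$ be $(\rho_T,\rho_{T'})$ or $(\lambda_T,\lambda_{T'})$. If $m\ne m'$,
these markings differ at exactly one node, and the first coordinates of $s(T,m)$
and $s(T',m')$ are different. If $m=m'$, then $m(b)\ne m(c)$, and by Proposition
\ref{ret} one of the last two coordinates is different. In both cases
$\sg(T)\ne\sg(T')$.\hfill$\square$
\medskip

It follows that $\R_n$ has an independent set containing at least $1/64$ of all
trees. The theorem can also be read as a statement on the congruence of
\cite{HNT}. Let $\pp(\sigma)$ be the binary search tree obtained by inserting the
letters of a permutation $\sigma$ from right to left.

\begin{corollary}
Two permutations $\sigma$ and $\tau$ which differ by the exchange of two adjacent
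letters are sylvester congruent if and only if
$\sg(\pp(\sigma))=\sg(\pp(\tau))$.
\end{corollary}

\begin{proof}
The class of $T=\pp(\sigma)$ consists of the permutations in which each node of
$T$ precedes its parent. If the exchanged letters are not a child and its parent,
$\tau$ is again such a permutation. If they are, $\tau$ belongs to the class of
the tree obtained by rotating this pair, and Theorem \ref{main} applies.
\end{proof}

It is essential that the weight of a node in (\ref{sg}) depends on the rest of
the tree. Suppose that one coloured the triangulations of a polygon by adding up
fixed weights attached to their triangles, in a given finite abelian group. By
Ramsey's theorem, a large polygon has four vertices whose four triangles have the
same weight, and the flips in that quadrilateral would preserve the colour.

\medskip
We turn to general triangulations. Some of their flips will be rotations in a
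forest of binary trees. The others will be handled by the following classical
lemma, which goes back to Newman \cite{Ne}.

\begin{lemma}\label{dia}
Consider a directed graph with no infinite directed walk. Assume that whenever
$x\to y$ and $x\to z$ with $y\ne z$, there is a vertex $w$ such that $y\to w$ and
$z\to w$. Then the underlying graph is bipartite.
\end{lemma}

\begin{proof}
We show by well-founded induction that all maximal directed walks from $x$ have
the same length $\ell(x)$. This holds if $x$ has no successor. Otherwise $\ell$
is defined on the successors of $x$, and any two distinct successors satisfy
$\ell(y)=\ell(w)+1=\ell(z)$, which proves the claim. The parity of $\ell$ is then
a proper colouring.
\end{proof}

By a {\it labelled surface} we mean a finite set of triangles, each with three
distinct positive integers at its corners, in which some sides are glued in
pairs. Two glued sides must carry the same two labels. Labelled surfaces are
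taken up to isomorphism. If triangles $xyz$ and $xyt$ are glued along $xy$ and
$z\ne t$, a {\it flip} replaces them by triangles $xzt$ and $yzt$ glued along
$zt$, and the four outer sides keep their gluings. The resulting graph contains
the flip graph of the simplicial triangulations, with vertex set
$\{1,\dots,n\}$, of any compact surface, orientable or not.

\begin{theorem}\label{lab}
The flip graph of all labelled surfaces is $256$-colourable. The flip graph of
the triangulations of any finite set of points in the plane is $128$-colourable.
\end{theorem}

\begin{proof}
In a triangle with labels $i<j<k$, call $ik$ the {\it base}, $ij$ the {\it left
side} and $jk$ the {\it right side}. If $a<b<c<d$ are the four labels involved in
a flip, the two diagonals are exchanged in one of three ways:
$$
{\rm(I)}\quad ac\leftrightarrow bd\,,\qquad
{\rm(II)}\quad ad\leftrightarrow bc\,,\qquad
{\rm(III)}\quad cd\leftrightarrow ab\,.
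$$

Say that a triangle $t$ is the left (right) child of $t'$ if the base of $t$ is
glued to the left (right) side of $t'$. A triangle has at most one parent and at
most one child of each sort. There is no cycle, since the base of a child spans a
smaller interval than that of its parent. The triangles thus form a forest of
binary trees.

In a flip of type (I), $abc$ is the left child of $acd$ beforehand, and $bcd$ is
the right child of $abd$ afterwards. Among the outer sides, $ad$ is a base in
both surfaces, and $ab$, $bc$, $cd$ are bases in neither. Hence the flip performs
the rotation (\ref{rot}) in one tree of the forest, where $A$, $B$, $C$ are the
subtrees attached to $ab$, $bc$, $cd$, and it leaves the other trees unchanged. By
Theorem \ref{main}, it changes the sum in $(\Z/2\Z)^6$ of the signatures of the
trees. So the flips of type (I) form a $64$-colourable graph.

Orient the flips of type (II) from $ad$ to $bc$. The removed diagonal is the base
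of both its triangles. Two such flips of the same surface therefore involve
disjoint pairs of triangles, and they commute. Each of them decreases the sum of
$j-i$ over all sides $ij$ with $i<j$. By Lemma \ref{dia}, these flips form a
bipartite graph. The same holds for type (III), oriented from $cd$ to $ab$: the
removed diagonal is the right side of both its triangles, and the sum of $i+j$
decreases. This gives $64\cdot2\cdot2$ colours.

Finally, label a planar point set in the order given by a generic linear form.
The two diagonals of a convex quadrilateral cross, whereas the segments $ab$ and
$cd$ have disjoint projections. Type (III) does not occur, and $64\cdot2$ colours
suffice.
\end{proof}

The flip graphs of Teichm\"uller theory require a further argument, since the
corners of a triangle may then coincide. Let $S$ be a compact connected oriented
surface with a nonempty finite set of marked points, at least one on each
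boundary component. Its ideal triangulations are taken up to isotopy, and an arc
can be flipped when it borders two distinct triangles \cite{FST}. The flip graph
is in general infinite.

\begin{theorem}\label{ideal}
The flip graph of the ideal triangulations of $S$ is $2^{13}$-colourable,
whatever the genus and the number of marked points.
\end{theorem}

\begin{proof}
We may assume that $S$ has an ideal triangulation. Choose a hyperbolic metric
with geodesic boundary in which the marked points are at infinity. The
fundamental group $\Gamma$ of this hyperbolic surface is free. It acts on the set
$V$ of lifts of the marked points, which lies on the circle at infinity. The
stabilizer of a point of $V$ is trivial for a boundary point, and is a maximal
cyclic subgroup for a puncture.

If $H$ is a trivial or maximal cyclic subgroup of a free group $\Gamma$, then
$\Gamma/H$ has a $\Gamma$-invariant total order \cite{ADS}. Placing the orbits
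one after another, we obtain a $\Gamma$-invariant total order on $V$. A lifted
triangle has three distinct vertices, and a lifted quadrilateral has four. Thus
every triangle of $S$ has a base, a left side and a right side, which do not
depend on the triangulation containing it, and every flip has a type (I), (II) or
(III).

A graph is $k$-colourable if all its finite subgraphs are \cite{BE}. We may
therefore fix a finite set of arcs, number them, and consider only the
triangulations made of these arcs. Call a family of oriented flips {\it
independent} if any two of its members starting from the same triangulation
involve disjoint pairs of triangles, and each remains in the family after the
other has been performed. Split such a family in two, according to whether the
new arc has a larger or a smaller number than the old one. In each half the sum
of the numbers of the arcs is strictly monotone, so Lemma \ref{dia} applies. An
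independent family is thus covered by two bipartite graphs. As in the preceding
proof, types (II) and (III) are independent families.

For type (I), define parents and children as before. There may now be cycles,
possibly of length $1$. They are disjoint, since a triangle has at most one
parent. Call a triangle {\it cyclic} if it lies on a cycle. Going from children
to parents, the cycle leaves such a triangle through its base and enters it
through exactly one of its other two sides. The triangles which are not cyclic
form a forest of binary trees.

Consider a flip from $ac$ to $bd$, and merge its two triangles into a single node
$Q$, with base $ad$ and other sides $ab$, $bc$, $cd$. The resulting parent
relation is the same before and after the flip. In particular, the flip does not
affect which of the other triangles are cyclic, nor the sides through which they
are entered. There are three cases.

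(a) $Q$ lies on no cycle. The flip is then a rotation in the forest, and changes
the sum of the signatures of its trees.

(b) A cycle enters $Q$ through $ab$ or $cd$. It passes through both triangles of
$Q$ in one triangulation, and through only one of them in the other. The parity
of the number of cyclic triangles changes.

(c) A cycle enters $Q$ through $bc$. Before the flip, it enters $abc$ through its
right side, and then its parent $acd$ through its left side. A cyclic triangle
belongs to at most one such pair: with its parent if it is entered on the right,
and with its left child if it is entered on the left. These flips therefore form
an independent family.

The three cases require $64$, $2$ and $4$ colours, and types (II) and (III)
require $4$ each. The product is $2^{13}$.
\end{proof}

Two other families are built from associahedra. One consists of the generalized
associahedra of Fomin and Zelevinsky \cite{FZ}, whose graphs are the exchange
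graphs of the cluster algebras of finite type. The other comes from Thompson's
group $F$, which is generated by the rotations $a_\alpha$ at all positions
$\alpha\in\{0,1\}^*$ of the infinite binary tree \cite{De}.

\begin{corollary}
The graph of every generalized associahedron is $256$-colourable. The Cayley
graph of $F$ with respect to the infinite family $(a_\alpha)$ is
$64$-colourable.
\end{corollary}

\begin{proof}
A Cartesian product of $k$-colourable graphs is $k$-colourable, by adding the
colours modulo $k$, so it suffices to consider irreducible types. Type $A$ is
Theorem \ref{main}, and in the exceptional types the degree is at most $8$.

In types $B_n$ and $C_n$, the vertices are the centrally symmetric triangulations
of a $(2n+2)$-gon \cite{FZ}, each of which has exactly one diameter. The flips of
the diameter form a matching, and the other flips form disjoint copies of $\R_n$.

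In type $D_n$, the vertices are the tagged triangulations of a once-punctured
$n$-gon \cite{FST}. Each has at least two radii, that is, arcs ending at the
puncture, and those which contain a given radius form an associahedron of type
$A_{n-1}$. The flips which preserve all radii thus form a $64$-colourable graph.
Those which exchange a radius with an arc that is not a radius change the parity
of the number of radii. A radius is exchanged with a radius only when there are
exactly two of them. They then lie in a once-punctured digon, and these flips
form disjoint $4$-cycles. This gives $64\cdot2\cdot2$ colours.

Lastly, any finitely many elements $g$ of $F$ can be represented by pairs of
trees $(K,T_g)$ with the same first tree $K$. If $g$ and $ga_\alpha$ are among
them, the pair $(T_g,T_{ga_\alpha})$ represents $a_\alpha$, so its two trees
differ by the rotation at $\alpha$. Hence $g\mapsto\sg(T_g)$ is a proper colouring
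of the subgraph induced on these elements, and we conclude by \cite{BE}.
\end{proof}

Since $\R_n$ is a subgraph of $\R_{n+1}$, the sequence $\chi(\R_n)$ is eventually
constant. We have not determined its limit, which lies between $4$ and $64$. Nor
do we know whether an absolute bound holds for all lattice quotients of the weak
order, of which the sylvester quotient is the basic example.

\footnotesize
\begin{thebibliography}{99}

\bibitem{ARSW} L. Addario-Berry, B. Reed, A. Scott, D.R. Wood,
A logarithmic bound for the chromatic number of the associahedron,
arXiv:1811.08972.

\bibitem{ADS} Y. Antol\'\i n, W. Dicks, Z. \v Suni\'c,
Left relatively convex subgroups, in: Topological methods in group theory,
London Math. Soc. Lecture Note Ser. 451, Cambridge University Press, 2018.

\bibitem{BCIK} B.A. Berendsohn, J. Cardinal, J. Iacono, L. Kozma,
The chromatic number of the associahedron: simple and logarithmic,
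arXiv:2610.11426.

\bibitem{BE} N.G. de Bruijn, P. Erd\H os,
A colour problem for infinite graphs and a problem in the theory of relations,
Indag. Math. 13 (1951), 371--373.

\bibitem{De} P. Dehornoy,
Geometric presentations for Thompson's groups,
J. Pure Appl. Algebra 203 (2005), 1--44.

\bibitem{FM} R. Fabila-Monroy, D. Flores-Pe\~naloza, C. Huemer, F. Hurtado,
J. Urrutia, D.R. Wood,
On the chromatic number of some flip graphs,
Discrete Math. Theor. Comput. Sci. 11 (2009), no. 2, 47--56.

\bibitem{FST} S. Fomin, M. Shapiro, D. Thurston,
Cluster algebras and triangulated surfaces. Part I: Cluster complexes,
Acta Math. 201 (2008), 83--146.

\bibitem{FZ} S. Fomin, A. Zelevinsky,
$Y$-systems and generalized associahedra,
Ann. of Math. 158 (2003), 977--1018.

\bibitem{HNT} F. Hivert, J.-C. Novelli, J.-Y. Thibon,
Un analogue du mono\"\i de plaxique pour les arbres binaires de recherche,
C. R. Math. Acad. Sci. Paris 335 (2002), 577--580.

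\bibitem{HT} S. Huang, D. Tamari,
Problems of associativity: a simple proof for the lattice property of systems
ordered by a semi-associative law,
J. Combin. Theory Ser. A 13 (1972), 7--13.

\bibitem{LR} J.-L. Loday, M.O. Ronco,
Order structure on the algebra of permutations and of planar binary trees,
J. Algebraic Combin. 15 (2002), 253--270.

\bibitem{Ne} M.H.A. Newman,
On theories with a combinatorial definition of ``equivalence'',
Ann. of Math. 43 (1942), 223--243.

\bibitem{OW} S. Oum, D.R. Wood,
A double-logarithmic upper bound on the chromatic number of the associahedron,
arXiv:2609.39015.

\end{thebibliography}
\end{document}
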